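# SRB measures and Pesin's entropy formula for singular stochastic delay equations and the stochastic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ledrappier and Young proved that random diffeomorphisms with an absolutely continuous stationary measure satisfy Pesin's entropy formula, and that their sample measures are SRB measures when the top Lyapunov exponent is positive. We prove an infinite-dimensional version, in which absolute continuity is replaced by transversality of the noise to the centre-stable space. It applies to singular stochastic delay equations with elliptic noise, and to the two-dimensional Navier–Stokes equations forced on as few as four Fourier modes. We also give a scalar delay equation whose SRB measures have arbitrarily large unstable dimension.

## 1. Introduction

### 1.1 The problem and previous results

A delay equation

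$$dy_t=b(y_t,y_{t-1})\,dt+\sigma(y_t,y_{t-1})\,dW_t \tag{1.1}$$

with delay in the diffusion coefficient need not generate a stochastic flow [Mo]. Ghani Varzaneh, Riedel and Scheutzow [GRS] showed that it generates a cocycle on spaces of controlled rough paths. Ghani Varzaneh and Riedel [GR1] then constructed stable and unstable manifolds near random fixed points.

This leaves open how the statistically stationary state is related to these manifolds. The same question arises for stochastic PDEs.

In finite dimensions the answer is the theorem of Ledrappier and Young [LY] quoted in the abstract. Biskamp [Bi] extended the entropy formula to $\mathbb R^d$. Lian and Zhang [LZ] recently proved uniqueness of the SRB measure for dissipative elliptic SDEs. Blumenthal and Young [BY2] gave a geometric proof on compact manifolds. They point out that the original proof uses densities on stable manifolds, which rules out a direct extension to dissipative PDEs.

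In infinite dimensions, Ruelle's inequality and the *equivalence* of the SRB property with the entropy formula are known under compactness and further assumptions [LS, BY1, LuZ]. These results do not say when either property holds. SRB measures have been constructed for special deterministic equations, for example in [LWY]. For the stochastic Navier–Stokes equations, recent work establishes unique ergodicity of projective processes [LLL, PR]. To my knowledge, the Ledrappier–Young theorem was known neither for those equations nor for (1.1).

### 1.2 The general theorem

Let $E$ be a separable Banach space and $\Xi$ a Polish space. Let $f:\Xi\times E\to E$ be Borel, with each $f(s,\cdot)$ of class $C^1$. Let $\Omega=(\Xi\times E)^{\mathbb Z}$, with coordinates $(\xi_n,X_n)$ and shift $\theta$. Write $f_n=f(\xi_n,\cdot)$, $\xi=(\xi_n)_{n\in\mathbb Z}$ and $\xi^+=(\xi_n)_{n\ge0}$.

Let $\mathbb P$ be an ergodic $\theta$-invariant probability under which $X_{n+1}=f_n(X_n)$ almost surely. We assume:

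**(H)** The operator $A=Df_0(X_0)$ is compact. There is a random variable $\ell\ge1$ with $\mathbb E\log\ell<\infty$ such that $Df_0$ is bounded by $\ell$ and is $\ell$-Lipschitz on the closed unit ball around $X_0$.

The cocycle $A^n=(A\circ\theta^{n-1})\cdots A$ has Lyapunov exponents $\lambda_1\ge\lambda_2\ge\cdots$, listed with multiplicity. Let $k<\infty$ be the number of positive exponents and $\chi$ their sum. There is an equivariant splitting $E=E^u\oplus E^{cs}$ with $\dim E^u=k$. We denote its projections by $\Pi^u,\Pi^{cs}$.

Our nondegeneracy condition is the following.

**(T)** There are random variables $Z\in\mathbb R^k$ and $\Gamma\in C^1(\mathbb R^k,E)$ such that:

- (T1) $X_0=\Gamma(Z)$ almost surely.
- (T2) The conditional law of $Z$ given $G=(\Gamma,\xi^+)$ is absolutely continuous.
- (T3) With positive probability, $\Pi^uD\Gamma(Z):\mathbb R^k\to E^u$ is invertible.

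In the applications, $Z$ consists of $k$ Gaussian coordinates of the recent noise.

Let $h$ be the entropy of $(\theta,\mathbb P)$ relative to $\xi$. This is the usual metric entropy of a random dynamical system. For $k\ge1$, the unstable manifold of an orbit $\omega$ is the set of orbits

$$W^u(\omega)=\{\omega':\ \xi(\omega')=\xi(\omega),\ \ e^{j\lambda_k/2}|X_{-j}(\omega')-X_{-j}(\omega)|\to0\text{ as }j\to\infty\}.$$

It is the union of the forward images of the $k$-dimensional local unstable manifolds of [GR1, GR2], although we will not need this fact.

Call a measurable partition *subordinate* if, after removing a null set, each atom lies in an unstable manifold and each unstable manifold contains at most countably many atoms. This includes the usual partitions whose atoms contain open pieces of leaves. Let $\mathcal H^k$ be $k$-dimensional Hausdorff measure on $E$. On a $k$-dimensional submanifold it is equivalent to volume.

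We say that $\mathbb P$ is **SRB** if $k\ge1$, subordinate partitions exist, and for each of them the conditional law of $X_0$ on almost every atom is absolutely continuous with respect to $\mathcal H^k$. In that case the sample measure $\operatorname{Law}(X_0\mid\xi)$ almost surely vanishes on every set of Hausdorff dimension less than $k$.

**Theorem 1.** *Under (H), $h\le\chi$. If moreover $k\ge1$ and (T) holds, then $\mathbb P$ is SRB and $h=\chi$.*

Zero exponents are allowed. The maps need not be injective or independent, and no compact invariant set is required.

### 1.3 Applications

In (1.1), let $y$ take values in $\mathbb R^d$ and let $W$ be a finite-dimensional Brownian motion. Assume that $\sigma\in C_b^\infty$ and that $b$ is the sum of a linear map and a $C_b^\infty$ map. An *ergodic stationary solution* is an Itô solution on $\mathbb R$ with the following properties:

- Future increments of $W$ are independent of the past of $y$ and of the past increments of $W$.
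- The joint law of $y$ and the increments of $W$ is invariant and ergodic under the unit time shift.
- $\sup_{[0,1]}|y|$ has moments of all orders.

Every invariant measure of the segment process that has all moments and is ergodic at time one gives such a solution.

**Theorem 2.** *Let $y$ be an ergodic stationary solution of (1.1). Suppose that, with positive probability, $\sigma(y_t,y_{t-1})$ has rank $d$ for all $t\in[0,3]$. Then the cocycle on controlled paths satisfies*

$$h=\sum_{\lambda_i>0}\lambda_i .$$

*If $\lambda_1>0$, the law of the solution is SRB.*

If $y$ is a function of the noise, then $h=0$, and hence $\lambda_1\le0$. So for an elliptic equation, an adapted random fixed point with all moments *never* has an unstable direction. Instability forces the stationary state to spread out along unstable manifolds.

Some rank assumption is necessary. If $b(x,x')=x$ and both $\sigma$ and $D\sigma$ vanish at the origin, then $y\equiv0$ has $h=0<\chi$.

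Next consider the vorticity equation on mean-zero $L^2(\mathbb T^2)$:

$$dw+(\mathcal Kw\cdot\nabla w)\,dt=\nu\Delta w\,dt+\sum_{j\in\mathcal Z}e_j\,dW^j. \tag{1.2}$$

Here $\mathcal K$ is the Biot–Savart operator and $(e_j)$ is the real Fourier basis. Assume that $\mathcal Z\subset\mathbb Z^2\setminus\{0\}$ is finite and symmetric, generates $\mathbb Z^2$, and contains two vectors of different lengths. Then there is a unique invariant measure, and it is mixing [HM1, HM2].

**Theorem 3.** *For every $\nu>0$, the stationary solution of (1.2) satisfies $h=\sum_{\lambda_i>0}\lambda_i$. If $\lambda_1>0$, its law is SRB.*

We do not determine the sign of $\lambda_1$ for (1.2). For delay equations we prove that the chaotic case occurs, already in dimension one.

**Theorem 4.** *For every $\kappa$, the equation*

$$dy_t=-y_t\,dt+\cos(\kappa y_{t-1})\,dW^1_t+\sin(\kappa y_{t-1})\,dW^2_t \tag{1.3}$$

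*has an ergodic stationary solution, unique in law, and $y$ is an Ornstein–Uhlenbeck process. As $\kappa\to\infty$, both $k$ and $h/\log\kappa$ tend to infinity. In particular, the joint law of noise and solution is SRB for all large $\kappa$.*

**Method.** Pushing forward discs to obtain SRB measures is the idea of [PS, BY2]. We apply it to $k$-dimensional discs generated by the noise. A compactness argument then shows that every set of positive probability meets a single unstable manifold in positive volume. This needs neither stable manifolds nor a reference measure on $E$. The entropy estimates use ideas of Mañé [Ma] and Katok [Ka].

## 2. Cones and good sets

We use the semi-invertible multiplicative ergodic theorem [GTQ, GR2] and its volume formulation [Bl, GRS]. Under (H) they give the following, on an invariant set of full measure to which we restrict from now on.

- For each real threshold, $E$ splits measurably and equivariantly into the finite-dimensional Oseledets spaces with exponents above the threshold and a closed complement. The norms of the projections are tempered, that is, subexponential along orbits.
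- On each of these Oseledets spaces $A$ is invertible, and $A^n$ has the corresponding exponential rate as $n\to\pm\infty$. On the complement, $\|A^n\|$ grows at the rate of the next exponent.
- The maximal expansion of $p$-dimensional volume by $A^n$ has rate $\lambda_1+\dots+\lambda_p$. The expansion of volume on $E^u$ has rate $\chi$.

In Sections 2–4 we assume $k\ge1$ and (T). Put $\varepsilon=\lambda_k/10$. There is a measurable $K\ge\ell$ with $K\circ\theta^{\pm1}\le e^\varepsilon K$ and

$$\|A^n\Pi^{cs}\|\le Ke^{\varepsilon n},\qquad \|A^{-n}\Pi^u\|\le Ke^{-9\varepsilon n}\qquad(n\ge0).$$

Indeed, the optimal constants $K'$ for the restrictions to $E^{cs}$ and $E^u$ are finite and satisfy $K'\le\ell\cdot K'\circ\theta$, so they are tempered. Multiply them by $\ell$ and the norms of the projections to obtain a tempered function $K''$. Then take $K=\sup_je^{-\varepsilon|j|}K''\circ\theta^j$.

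Define the Lyapunov norm

$$|v|_\omega=\max\Big\{\sup_{n\ge0}e^{9\varepsilon n}|A^{-n}\Pi^uv|,\ \sup_{n\ge0}e^{-\varepsilon n}|A^n\Pi^{cs}v|\Big\}.$$

Then $|v|/2\le|v|_\omega\le K|v|$. In these norms, $A$ expands $E^u$ by at least $e^{9\varepsilon}$ and $E^{cs}$ by at most $e^\varepsilon$.

For $s\in(0,1]$, set

$$C_\omega=\{v:|\Pi^{cs}v|_\omega\le s|\Pi^uv|_\omega\},\qquad \eta=\min\{\tfrac12,\ s(e^{2\varepsilon}-e^\varepsilon)\}.$$

**Lemma 2.1.** *Let $B$ be a linear operator with $\|B-A(\omega)\|\le\eta$ in the Lyapunov norms.*

*(a) If $v\in C_\omega$, then $Bv\in C_{\theta\omega}$ and $|Bv|_{\theta\omega}\ge e^{8\varepsilon}|v|_\omega$.*

*(b) If $v\notin C_\omega$, then $|\Pi^{cs}Bv|_{\theta\omega}\le e^{2\varepsilon}|\Pi^{cs}v|_\omega$.*

*Proof.* In (a), $|v|_\omega=|\Pi^uv|_\omega$. The unstable component of $Bv$ has norm at least $(e^{9\varepsilon}-\eta)|v|_\omega\ge e^{8\varepsilon}|v|_\omega$. The other component has norm at most $(se^\varepsilon+\eta)|v|_\omega\le se^{2\varepsilon}|v|_\omega$. For (b), use $|v|_\omega\le s^{-1}|\Pi^{cs}v|_\omega$. ∎

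For $|x-X_0|\le1$, we apply the lemma to the derivative $B=Df_0(x)$ and to the secant operator $B=\int_0^1Df_0(X_0+t(x-X_0))\,dt$. In the Lyapunov norms, both satisfy

$$\|B-A(\omega)\|\le2K(\omega)K(\theta\omega)\,|x-X_0|. \tag{2.1}$$

**Lemma 2.2.** *Every Borel set $N$ with $\mathbb P(N)>0$ contains a compact set $\Lambda$ of positive measure with the following data:*

- *constants $M\ge1$ and $s\in(0,1]$;*
- *a linear map $\pi:E\to\mathbb R^k$ with $\|\pi\|\le1$, and open balls $O,Q\subset\mathbb R^k$;*
- *a pair $(Z,\Gamma)$ that satisfies (T1) and (T2) and is continuous on $\Lambda$.*

*For every $\omega\in\Lambda$ they satisfy:*

**(G1)** *$K(\omega)\le M$, and $|v|_\omega\le M|\pi v|$ for $v\in C_\omega$.*

**(G2)** *$Z\in O$. With $L=\Pi^uD\Gamma(Z)$, for all $z\in O$ and $w\in\mathbb R^k$,*

$$|w|\le M|Lw|_\omega,\qquad |D\Gamma(z)w-Lw|_\omega\le\tfrac s2|Lw|_\omega .$$

**(G3)** *$\pi X_0\in Q$, and $\operatorname{diam}Q=r/(4M)$, where $r=\eta/(2M^2)$.*

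*Proof.* Countably many functionals separate the points of $E$. So we can choose $\pi$, $M_1\ge1$ and a set $N_1\subset N$ of positive measure on which $K\le M_1$ and $|u|_\omega\le M_1|\pi u|$ for all $u\in E^u$. With $s=1/(2M_1)$, (G1) holds on $N_1$ for every $M\ge2M_1$.

Take $(Z,\Gamma)$ from (T). For some $S<\infty$, the event $N_2$ that $L$ is invertible and $|\Pi^{cs}D\Gamma(Z)w|_\omega\le S|Lw|_\omega$ for all $w$ has positive probability. By ergodicity there is $m$ with $Se^{-8\varepsilon m}\le s/4$ and $\mathbb P(N_1\cap\theta^mN_2)>0$. Replace the pair by

$$\big(Z\circ\theta^{-m},\ \ f_{-1}\circ\dots\circ f_{-m}\circ(\Gamma\circ\theta^{-m})\big).$$

This preserves (T1). It preserves (T2) because the new $G$ is a function of the old $G\circ\theta^{-m}$.

On $N_1\cap\theta^mN_2$, the new $L$ is invertible and $|D\Gamma(Z)w-Lw|_\omega\le\frac s4|Lw|_\omega$. By continuity of $D\Gamma$, each $\omega$ in this set satisfies (G2) for some rational ball $O$ and some integer $M\ge2M_1$. One choice of $(O,M)$ works on a set of positive measure. Restrict further to obtain (G3), and apply Lusin's theorem. ∎

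We call such a set $\Lambda$ *good*. Three consequences will be used repeatedly.

First, by (G2) and convexity of $O$, the vectors $D\Gamma(z)w$ and $\Gamma(z')-\Gamma(z)$ lie in $C_\omega$ for $z,z'\in O$. Their Lyapunov norms are at least $|w|/(2M)$ and $|z'-z|/(2M)$ respectively.

Second, let $\omega\in\Lambda$, $j\ge1$ and $|x-X_{-j}|\le re^{-5\varepsilon j}$. By (2.1), the corresponding derivative and secant operators of $f_{-j}$ satisfy

$$\|B-A(\theta^{-j}\omega)\|\le\eta e^{-3\varepsilon j}. \tag{2.2}$$

Third, put $\Lambda_n=\Lambda\cap\theta^{-n}\Lambda$. By ergodicity, $\mathbb P(\Lambda_n)\ge\mathbb P(\Lambda)^2/2$ for infinitely many $n$.

A *slice* of a subset of $\Lambda$ is its intersection with a level set of $G$. All points of a slice share the maps

$$\Gamma_j=f_{j-1}\circ\dots\circ f_0\circ\Gamma,\qquad \Phi_n=\pi\Gamma_n:\mathbb R^k\to\mathbb R^k,$$

and satisfy $X_j=\Gamma_j(Z)$. We write $|S|$ for the Lebesgue measure of $S\subset\mathbb R^k$.

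**Lemma 2.3.** *For each $c_0>0$ there is $c>0$ such that every compact $\Lambda'\subset\Lambda$ with $\mathbb P(\Lambda')\ge c_0$ has a slice $\Sigma$ with $|Z(\Sigma)|\ge c$.*

*Proof.* By (T2), $\operatorname{Law}(Z,G)\ll\operatorname{Leb}\otimes\operatorname{Law}(G)$. The compact set $(Z,G)(\Lambda')$ has mass at least $c_0$ for the first measure. So it has mass at least some $c=c(c_0)>0$ for the second. Apply Fubini's theorem. ∎

## 3. The SRB property

**Lemma 3.1.** *Let $\Lambda$ be good. There is a constant $C_0$ such that, for all large $n$ and all $\omega\in\Lambda_n$, there is a $C^1$ map $\psi:Q\to O$ with $\Phi_n\circ\psi=\mathrm{id}$ and $\psi(\pi X_n)=Z$. For $u,u'\in Q$ it satisfies*

$$|\Gamma_j(\psi u)-\Gamma_j(\psi u')|\le2Me^{-8\varepsilon(n-j)}|u-u'|\qquad(0\le j\le n), \tag{3.1}$$

$$|\det D\psi(u)|\le C_0|\det D\psi(u')|. \tag{3.2}$$

*Proof.* Consider the open neighbourhood of $Z$

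$$D=\{z\in O:\ |\Gamma_j(z)-X_j|<re^{-5\varepsilon(n-j)}\text{ for }0\le j\le n\}.$$

For $z\in D$ and $j<n$, let $B_j=Df_j(\Gamma_j(z))$ and $A_j=A(\theta^j\omega)$. By (2.2) at $\theta^n\omega$,

$$\|B_j-A_j\|\le\eta_j:=\eta e^{-3\varepsilon(n-j)}.$$

So all the vectors $D\Gamma_j(z)w$ lie in the cones. Lemma 2.1(a), together with (G1) at $\theta^n\omega$, gives

$$|D\Gamma_j(z)w|\le2Me^{-8\varepsilon(n-j)}|D\Phi_n(z)w|,\qquad |w|\le2M^2e^{-8\varepsilon n}|D\Phi_n(z)w|. \tag{3.3}$$

In particular, $\Phi_n$ is a local diffeomorphism on $D$.

Given $u\in Q$, lift the segment from $\pi X_n$ to $u$ through $\Phi_n$, starting at $Z$. As long as the lift $z(t)$ stays in $D$, (3.3) and (G3) give

$$|\Gamma_j(z(t))-X_j|\le\tfrac r2e^{-8\varepsilon(n-j)},\qquad |z(t)-Z|\le Mre^{-8\varepsilon n}.$$

For large $n$, the last bound is smaller than the distance from the compact set $Z(\Lambda)$ to $\partial O$. The lift therefore stays in a compact subset of $D$ and extends over the whole segment. Its endpoint $\psi(u)$ depends continuously on $u$. Hence $\psi$ is a $C^1$ right inverse of $\Phi_n$ with values in $D$. Integrating (3.3) along segments in $Q$ gives (3.1).

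For (3.2), let $L_j(z)=\Pi^uD\Gamma_j(z)$, an isomorphism from $\mathbb R^k$ onto $E^u(\theta^j\omega)$. By (G2), $L_0(z)=(I+R)L$ with $\|R\|\le\frac12$. Moreover,

$$L_{j+1}=A_j(I+R_j)L_j,\qquad R_j=A_j^{-1}\Pi^u(B_j-A_j)D\Gamma_jL_j^{-1}.$$

Here $R_j$ is an endomorphism of $E^u(\theta^j\omega)$ of Lyapunov norm at most $\eta_j$. Thus

$$(1-\eta_j)^k\le|\det(I+R_j)|\le(1+\eta_j)^k.$$

We have $\eta_j\le\frac12$, and $\sum_j\eta_j$ is bounded independently of $n$. So $|\det(L_n(z')^{-1}L_n(z))|$ is bounded uniformly in $n$, $\omega$ and $z,z'\in D$. Finally,

$$M^{-1}|L_n(z)w|_{\theta^n\omega}\le|D\Phi_n(z)w|\le2|L_n(z)w|_{\theta^n\omega}.$$

Passing from $L_n$ to $D\Phi_n$ therefore changes the ratio of determinants by at most $(2M)^k$. ∎

**Proposition 3.2.** *Every Borel set $N$ with $\mathbb P(N)>0$ contains a compact set $Y$ that lies in a single unstable manifold and satisfies $\mathcal H^k(X_0(Y))>0$.*

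*Proof.* Choose a good set $\Lambda\subset N$. By Lemma 2.3, for infinitely many $n$ there is a slice $\Sigma$ of $\Lambda_n$ such that $S=Z(\Sigma)$ has measure at least $c$, where $c>0$ is independent of $n$.

Lemma 3.1 assigns to each point of $\Sigma$ an inverse branch of the same map $\Phi_n$ over $Q$. If the images of two branches meet, then the branches agree at some point of $Q$. The set where they agree is open and closed, so they coincide. The distinct images are therefore disjoint open subsets of $O$ that cover $S$. One of these countably many branches satisfies

$$|S\cap\psi(Q)|\ge\frac c{|O|}\,|\psi(Q)|.$$

By (3.2), $|\Phi_n(S\cap\psi(Q))|\ge c':=c|Q|/(C_0|O|)$.

Let $Y_n\subset\Lambda$ be the closure of $\theta^n\{\omega\in\Sigma:Z(\omega)\in\psi(Q)\}$. Then $|\pi X_0(Y_n)|\ge c'$. Any two points $\omega,\omega'\in Y_n$ have the same $\xi_i$ for all $i\ge-n$. By (3.1), they also satisfy

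$$|X_{-j}(\omega)-X_{-j}(\omega')|\le re^{-8\varepsilon j}\qquad(0\le j\le n).$$

Since $\Lambda$ is compact, a subsequence of $(Y_n)$ converges in the Hausdorff metric to a compact set $Y\subset\Lambda$. Any two points of $Y$ have the same $\xi$ and satisfy the last inequality for every $j\ge0$. As $8\varepsilon>\lambda_k/2$, the set $Y$ lies in one unstable manifold.

Every open neighbourhood of $\pi X_0(Y)$ contains some $\pi X_0(Y_n)$. Hence $|\pi X_0(Y)|\ge c'$. Since $\pi$ is Lipschitz, $\mathcal H^k(X_0(Y))>0$. ∎

**Absolute continuity.** Let $\zeta$ be a subordinate partition, and let $\nu_\omega$ be the conditional law of $X_0$ on the atom $\zeta(\omega)$. For a finite Borel measure $\nu$ on $E$, put

$$S(\nu)=\Big\{x:\ \limsup_{i\to\infty}2^{ik}\nu(B(x,2^{-i}))=\infty\Big\}.$$

The $5r$-covering lemma gives $\mathcal H^k(S(\nu))=0$. The complement of $S(\nu)$ is a countable union of sets on which $\nu(B(x,t))\le Ct^k$ for all $t>0$. So $\nu\ll\mathcal H^k$ on that complement.

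The set $N=\{\omega:X_0(\omega)\in S(\nu_\omega)\}$ is measurable. Its intersection with each atom has $\mathcal H^k$-null image under $X_0$. By countability, the same holds for its intersection with each unstable manifold. Proposition 3.2 gives $\mathbb P(N)=0$. Therefore $\nu_\omega\ll\mathcal H^k$ almost surely.

**Existence of subordinate partitions.** By Lemma 2.2, countably many disjoint good sets cover almost all of $\Omega$. It suffices to partition one of them, $\Lambda$. Put

$$d(\omega,\omega')=\sup_{j\ge0}e^{5\varepsilon j}|v_j|,\qquad v_j=X_{-j}(\omega')-X_{-j}(\omega).$$

Write $\omega\sim\omega'$ if $\xi(\omega)=\xi(\omega')$ and $d(\omega,\omega')\le r$. This relation is closed.

Suppose $\omega\sim\omega'$. By (2.2), Lemma 2.1 applies to the secant operators that map $v_j$ to $v_{j-1}$. If some $v_i$ were outside its cone, then so would be every $v_j$ with $j\ge i$. Part (b) would then give

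$$|\Pi^{cs}v_i|\le e^{2\varepsilon j}\cdot Me^{\varepsilon j}\cdot re^{-5\varepsilon j}\longrightarrow0.$$

Thus $v_i$ would lie in $E^u$, a contradiction.

So every $v_j$ lies in its cone, and

$$|v_j|\le2Me^{-8\varepsilon j}|\pi v_0|\le\tfrac r2e^{-8\varepsilon j}.$$

Hence $\omega'\in W^u(\omega)$ and $d(\omega,\omega')\le r/2$. It follows that $\sim$ is transitive. A closed equivalence relation on a compact metric space defines a measurable partition.

Distinct classes in one unstable manifold are at $d$-distance at least $r$. The space $(W^u(\omega),d)$ embeds isometrically in the separable space $c_0(E)$, so it contains only countably many classes. This proves that $\mathbb P$ is SRB.

## 4. The lower bound for the entropy

For a countable partition $\mathcal P$ of $\Omega$ with finite entropy, put $\mathcal P^n=\bigvee_{j=0}^{n-1}\theta^{-j}\mathcal P$ and $h(\mathcal P)=\lim n^{-1}H(\mathcal P^n\mid\xi)$. Then $h=\sup_{\mathcal P}h(\mathcal P)$. We use the Shannon–McMillan theorem in the form

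$$-\tfrac1n\log\mathbb P(\mathcal P^n(\omega)\mid\xi^+)\longrightarrow h(\mathcal P)\quad\text{in }L^1. \tag{4.1}$$

To see that conditioning on $\xi^+$ suffices, write the left side as $n^{-1}\sum_{j<n}I_j\circ\theta^j$. Here $I_j$ is the information of $\mathcal P$ given $\theta\mathcal P,\dots,\theta^j\mathcal P$ and $(\xi_i)_{i\ge-j}$. By martingale convergence, $I_j$ converges in $L^1$ to a function with mean $h(\mathcal P)$. The ergodic theorem gives (4.1).

Let $\Lambda$ be good, and let $\tau$ be its first return time. On $\Lambda$ define

$$\rho=\frac{\eta}{4M^3}\prod_{j=0}^{\tau-1}\big(e^{2\varepsilon}\ell\circ\theta^j\big)^{-1}.$$

By Kac's formula, $i=\lceil\log(1/\rho)\rceil$ is integrable on $\Lambda$.

Let $\mathcal P$ have $\Lambda^c$ as one atom. Divide $\Lambda$ first by the value of $i$, and then by the grid cube of diameter $e^{-i}$ that contains $\pi X_0$. For each $i$ there are at most $Ce^{ki}$ such cubes, so $H(\mathcal P)<\infty$. This is Mañé's construction, applied to the finite-dimensional observable $\pi X_0$.

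**Claim.** *If $\omega,\omega'\in\Lambda_n$ lie in the same slice and the same atom of $\mathcal P^n$, and $Z(\omega)\ne Z(\omega')$, then $\pi X_n(\omega)\ne\pi X_n(\omega')$.*

*Proof.* Put $v_j=X_j(\omega')-X_j(\omega)$. By (G2), $v_0$ is a nonzero cone vector.

Suppose that $v_j$ is a nonzero cone vector at a time $j<n$ with $\theta^j\omega\in\Lambda$. The two shifted points lie in the same atom of $\mathcal P$. So (G1) gives $|v_j|\le2M|\pi v_j|\le2M\rho(\theta^j\omega)$.

Until the next return, $|v|$ grows by at most the factor $\ell$ at each step. The definition of $\rho$ keeps it below $1$, and keeps the right side of (2.1) at most $\eta$. By Lemma 2.1(a), $v$ is again a nonzero cone vector at the next return. By induction this holds at time $n$, and (G1) gives $\pi v_n\ne0$. ∎

Fix $\delta>0$. On $\Lambda_n$, (G1) and (G2) show that $|\det D\Phi_n(Z)|$ is at least a constant times the volume expansion of $A^n|_{E^u}$. Combine this with (4.1). For infinitely many $n$ we obtain a compact set $\Lambda_n'\subset\Lambda_n$, of measure at least $\mathbb P(\Lambda)^2/4$, on which

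$$|\det D\Phi_n(Z)|\ge e^{n(\chi-\delta)},\qquad \mathbb P(\mathcal P^n(\omega)\mid\xi^+)\ge e^{-n(h(\mathcal P)+\delta)}.$$

By Lemma 2.3, $\Lambda_n'$ has a slice $\Sigma$ with $|Z(\Sigma)|\ge c$. Since $\xi^+$ is constant on $\Sigma$, the slice meets at most $e^{n(h(\mathcal P)+\delta)}$ atoms $P$ of $\mathcal P^n$.

By the claim, $\Phi_n$ maps each $Z(\Sigma\cap P)$ injectively into $Q$. The area formula gives $|Z(\Sigma\cap P)|\le|Q|e^{-n(\chi-\delta)}$. Therefore

$$c\le|Q|\,e^{n(h(\mathcal P)-\chi+2\delta)}$$

for infinitely many $n$. This proves $h\ge\chi$.

## 5. The upper bound for the entropy

Here we assume only (H). Let $k_0$ be the number of nonnegative exponents. Fix $\delta>0$ so small that no exponent lies in $[-3\delta,0)$. For a large integer $m$, put

$$q=\lceil\delta m\rceil,\qquad \ell_m=\prod_{j=0}^{m-1}\ell\circ\theta^j,\qquad F=f_{m-1}\circ\dots\circ f_0,\qquad N_*=e^{m(\chi+4k_0\delta)}.$$

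**One block.** Call $\omega$ *regular* if the following two conditions hold:

- $\|A^m\Pi_i\|\le e^{m(\mu_i+\delta)}$ for every Oseledets projection $\Pi_i$ with exponent $\mu_i\ge0$.
- $\|A^m(I-\sum_i\Pi_i)\|\le e^{-2\delta m}$, where the sum is over these projections.

The probability of being regular tends to $1$ as $m\to\infty$.

Let $\omega$ be regular and $m$ large. Cover each finite-dimensional component by balls of radius $e^{-2\delta m}$. This covers the image of the unit ball under $A^m$ by at most $3^{k_0}e^{m(\chi+3k_0\delta)}\le N_*$ sets. Each has diameter at most $2(k_0+1)e^{-2\delta m}\le e^{-q}/2$.

Put $t=-q$ on the regular set and $t=\lceil\log\ell_m\rceil$ elsewhere. The variables $m^{-1}\log\ell_m$ are uniformly integrable, so $\mathbb Et<0$ for large $m$. Fix such an $m$ that also satisfies $q+1\le2\delta m$.

On the ball of radius $1/\ell_m$ around $X_0$, the map $F$ and its initial partial compositions are $\ell_m$-Lipschitz. Summing the one-step Taylor errors gives

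$$|F(x)-F(X_0)-A^m(x-X_0)|\le m\ell_m^2|x-X_0|^2.$$

Put $R=e^{-q}/(4m\ell_m^2)$. We obtain:

$(*)$ *If $X_0(\omega)\in Y\subset E$ and $\operatorname{diam}Y\le\varrho\le R(\omega)$, then $F(Y)$ is a union of at most $N_*$ sets of diameter at most $e^{t(\omega)}\varrho$.*

**Many blocks.** Let $t_i=t\circ\theta^{im}$ and $S_i=t_0+\dots+t_{i-1}$. Apply the ergodic theorem to $\theta^m$. It gives $\lim S_i/i<0$ on a set of positive measure, and $\log R\circ\theta^{im}=o(i)$ almost surely.

Hence, for any $\delta'\in(0,1)$, there are $\varrho_0>0$, $n_0$ and a compact set $\Lambda$ of positive measure on which

$$\varrho_0e^{S_i}\le\delta'R\circ\theta^{im}\quad(i\ge0),\qquad S_n\le0\quad(n\ge n_0).$$

Fix $\xi^+$ and $n\ge n_0$, and consider the points of $\Lambda$ with this $\xi^+$. Divide them according to $(t_0,\dots,t_{n-1})$. These are integers $\ge-q$ with sum $\le0$, so there are at most $\binom{(q+1)n}{n}\le e^{2\delta mn}$ possibilities.

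Divide further using a fixed finite cover of $X_0(\Lambda)$ by sets of diameter at most $\varrho_0$. Then apply $(*)$ successively $n$ times, each time at one point of each nonempty piece. We obtain at most

$$C\exp\big(nm(\chi+(4k_0+2)\delta)\big)$$

pieces. On each piece, every $X_j$ with $0\le j<nm$ varies by at most $\delta'$.

**Conclusion.** Let $\mathcal A$ be a finite partition of $E$ whose boundary $\partial\mathcal A$ is null for the law of $X_0$. Let $\mathcal P=X_0^{-1}\mathcal A$. Given $\beta>0$, choose $\delta'$ with $\mathbb P(\operatorname{dist}(X_0,\partial\mathcal A)\le\delta')<\beta$.

With probability tending to one, $X_j$ is within $\delta'$ of $\partial\mathcal A$ for at most $\beta nm$ indices $0\le j<nm$. A piece that contains such an orbit meets at most $(\#\mathcal A)^{\beta nm}$ atoms of $\mathcal P^{nm}$. These orbits make up at least half of the measure of $\Lambda$ for large $n$. So (4.1) gives

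$$h(\mathcal P)\le\chi+(4k_0+2)\delta+\beta\log\#\mathcal A.$$

Let $\beta$ and $\delta$ tend to zero. There is an increasing sequence of such partitions $\mathcal A$ that generates the Borel sets of $E$. The translates of the corresponding $\mathcal P$, together with $\xi$, generate the Borel sets of $\Omega$. Therefore $h\le\chi$, and Theorem 1 is proved. ∎

## 6. Delay equations: proof of Theorem 2

### 6.1 The cocycle

Fix $\frac13<\alpha<\gamma<\frac12$ and write $y_{s,t}=y_t-y_s$. For $\beta\in\{\alpha,\gamma\}$, let $\mathcal D_n^\beta$ be the Banach space of controlled paths on $[n-1,n]$. Its elements are pairs $(y,y')$ with

$$y'\in C^\beta,\qquad y_{s,t}-y'_sW_{s,t}=O(|t-s|^{2\beta}).$$

Let $\mathbf W$ be the delayed Itô rough path over $W$. Its $\gamma$-norm $\|\mathbf W\|$ on a bounded interval has all moments [GRS, Proposition 2.2].

We use the following deterministic result [GR1, Proposition 1.9, Theorems 1.10, 1.12 and 1.13, Corollary 1.11, Remark 1.15]. For any delayed $\gamma$-rough path $\mathbf W$, the solution map $\mathcal S_n:\mathcal D_n^\alpha\to\mathcal D_{n+1}^\alpha$ is well defined and $C^1$. Its derivative solves the linearized equation. On the ball of radius $\varrho$, the norm and the Lipschitz constant of $D\mathcal S_n$ are at most $\exp P(\|\mathbf W\|,\varrho)$, for a polynomial $P$.

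Both $\mathcal S_n$ and its derivative take values in $\mathcal D^\gamma_{n+1}$, and the derivative is bounded as an operator into this space. Indeed, paths in $\mathcal D^\alpha$ are $\gamma$-Hölder, so the Gubinelli derivative prescribed by the equation is $\gamma$-Hölder. The rough integral estimate [GRS, Theorem 1.5] gives a remainder of order $|t-s|^{2\gamma}$.

For the stationary solution, put $y'_t=\sigma(y_t,y_{t-1})$. The Burkholder–Davis–Gundy inequality gives, for all $p\ge2$ and $|t-s|\le1$,

$$\|y'_{s,t}\|_{L^p}\le C_p|t-s|^{1/2},\qquad\|y_{s,t}-y'_sW_{s,t}\|_{L^p}\le C_p|t-s|. \tag{6.1}$$

By the Kolmogorov argument of [FH, Theorem 3.1], $\|(y,y')\|_{\mathcal D^\gamma_n}$ has all moments. The area terms in the Riemann sums defining the rough integral are martingale differences, and their sum tends to zero in $L^2$. So the rough and Itô integrals agree, and $y$ solves the rough equation.

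### 6.2 A fixed state space and condition (H)

We trivialize the spaces $\mathcal D_n^\alpha$ by a Schauder paraproduct, an idea from [GIP]. See also [GRST]. Translate the interval to $[0,1]$ and expand

$$W_t=W_0+tW_{0,1}+\sum_Jw_J\Delta_J(t).$$

Here $J$ runs over the dyadic intervals, $\Delta_J$ is the tent function of height one on $J$, and $|w_J|\le\|W\|_\gamma|J|^\gamma$. Define $I(y')=\sum_Jy'_{\min J}\,w_J\Delta_J$.

At each dyadic level, at most two tents contribute to an increment over $[s,t]$. With $\tau=t-s$, it follows that

$$
\begin{aligned}
|I(y')_{s,t}-y'_sW_{s,t}|&\le C\|y'\|_{C^\beta}\|W\|_\gamma\Big(\tau+\sum_{i\ge0}(2^{-i}+\tau)^\beta2^{-i\gamma}\min(1,2^i\tau)\Big)\\
&\le C\|y'\|_{C^\beta}\|W\|_\gamma\,\tau^{\beta+\gamma},
\end{aligned}
$$

because $\beta+\gamma<1$. Thus $T_n(y,y')=(y-I(y'),y')$ is an isomorphism from $\mathcal D_n^\beta$ onto $C^{2\beta}\times C^\beta$. Both $T_n$ and its inverse have norm at most $C(1+\|W\|_\gamma)$.

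Let $E$ be the closure of $C^{2\gamma}\times C^\gamma$ in $C^{2\alpha}\times C^\alpha$. This space is separable, and $C^{2\gamma}\times C^\gamma$ embeds compactly in it. Let $\xi_n$ be the increments of $W$ on $[n-1,n+1]$, and put

$$f_n=T_{n+1}\mathcal S_nT_n^{-1},\qquad X_n=T_n\big((y,y')|_{[n-1,n]}\big).$$

Set $f=0$ on the null set of noises where the lift is undefined. Point evaluations generate the Borel sets of $E$, so these maps are measurable. Condition (H) now follows from §6.1. The maps $T_n$ depend only on the noise and have tempered norms, so they do not affect the exponents, the entropy or the SRB property.

### 6.3 Approximate null controllability

Write $b_1,b_2,\sigma_1,\sigma_2$ for the partial derivatives of the coefficients along $y$. For a control $\varphi$ supported in $[-4,-1]$, consider on $[-4,0]$ the equation

$$dv_t=(b_1v_t+b_2v_{t-1}+\sigma\varphi_t)\,dt+(\sigma_1v_t+\sigma_2v_{t-1})\,d\mathbf W_t.$$

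On $[n,n+1]$, let $J$ solve $dJ=b_1J\,dt+\sigma_1J\,dW$ with $J_n=I$. Almost surely $J$ is invertible, and both $J$ and $J^{-1}$ belong to $\mathcal D^\gamma$. Variation of constants gives

$$v=v^0+Jg,\qquad g_t=\int_n^tJ_s^{-1}\sigma(y_s,y_{s-1})\varphi_s\,ds, \tag{6.2}$$

where $v^0$ is the uncontrolled continuation of $v|_{[n-1,n]}$.

Let $\mathcal R\varphi=T_0(v|_{[-1,0]})$ be the response to $\varphi$ with zero initial segment. Fix $p<\infty$ with $1-1/p>2\gamma$. By (6.2), $\mathcal R$ extends to a bounded operator from $L^p(-4,-1)$ to $E$.

**Lemma 6.1.** *Almost surely on the event that $\sigma(y_t,y_{t-1})$ has rank $d$ throughout $[-4,-1]$, the closure of the range of $\mathcal R$ contains $E^u$.*

*Proof.* The space $E^u(\omega)$ lies in the range of $A^4(\theta^{-4}\omega)$. So it suffices to steer any initial segment on $[-5,-4]$ arbitrarily close to zero in $\mathcal D_0^\alpha$.

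By the rank assumption, on each of the first three unit intervals we may choose any smooth $g$ in (6.2) that vanishes at the left endpoint. Fix $\delta>0$. The constants below depend on $\omega$ but not on $\delta$.

*On $[-4,-3]$*, choose $g$ so that $v_{-3}=0$.

*On $[-3,-2]$*, the path $J^{-1}v^0$ is $\gamma$-Hölder and starts at zero. Approximate it in $C^\alpha$ by a smooth path $-g$ with the same endpoints. This gives $v_{-2}=0$ and $\|v\|_{C^\alpha[-3,-2]}\le\delta$.

*On $[-2,-1]$*, the path $w=J^{-1}v^0\in\mathcal D^\gamma$ starts at zero. By the product rule, its Gubinelli derivative is

$$w'_t=J_t^{-1}\sigma_2v_{t-1}.$$

Hence $\|w'\|_{C^\alpha}\le C\delta$. The path $w-I(w')$ lies in $C^{2\gamma}$ and starts at zero. Choose a smooth $g$, starting at zero, with $\|w-I(w')+g\|_{C^{2\alpha}}\le\delta$. Then $|T_{-1}(w+g,w')|\le C\delta$. So $v=J(w+g)$ has norm at most $C\delta$ in $\mathcal D^\alpha_{-1}$.

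*On $[-1,0]$* there is no control. Since $D\mathcal S_{-1}$ is bounded, the final segment has norm at most $C\delta$. ∎

### 6.4 Condition (T)

Assume $k\ge1$. Fix a countable subset of $C_c^\infty(-4,-1)$ that is dense in $L^p$. On the event in Lemma 6.1, its image under $\Pi^u\mathcal R$ spans $E^u$.

By countability, there are *deterministic* smooth controls $\varphi_1,\dots,\varphi_k$ such that the vectors $\Pi^u\mathcal R\varphi_i$ form a basis of $E^u$ with positive probability. We may take these controls orthonormal in $L^2$. Put

$$Z_i=\int\varphi_i\cdot dW,\qquad dW^\perp=dW-\sum_iZ_i\varphi_i\,dt.$$

Let $\mathcal G$ be generated by $(y_t)_{t\le-4}$ and the increments of $W^\perp$. Then $Z$ is a standard Gaussian vector independent of $\mathcal G$. The increments of $W$ and $W^\perp$ agree after time $-1$, so $\xi^+$ and $T_0$ are $\mathcal G$-measurable.

Let $\mathbf W^\perp$ be the corresponding smooth translate of $\mathbf W$. Its areas are limits in probability of left-point Riemann sums of $W^\perp$. So it is $\mathcal G$-measurable up to null sets. For $z\in\mathbb R^k$, solve

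$$dy^z_t=\Big(b(y^z_t,y^z_{t-1})+\sigma(y^z_t,y^z_{t-1})\sum_iz_i\varphi_i(t)\Big)dt+\sigma(y^z_t,y^z_{t-1})\,d\mathbf W^\perp_t$$

on $[-4,0]$, starting from $(y,y')|_{[-5,-4]}$. Set $\Gamma(z)=T_0(y^z|_{[-1,0]})$.

The map $\Gamma$ is $\mathcal G$-measurable, which gives (T2). It is $C^1$: adjoin $t$ and $z$ as state variables, cut off in $z$, and apply the result quoted in §6.1. Translating back to $\mathbf W$ gives $\Gamma(Z)=X_0$ and $\partial_i\Gamma(Z)=\mathcal R\varphi_i$. These identities give (T1) and (T3).

Theorem 2 now follows from Theorem 1. When $k=0$, the inequality $h\le\chi=0$ already gives the entropy formula. ∎

## 7. Navier–Stokes: proof of Theorem 3

Let $E$ be mean-zero $L^2(\mathbb T^2)$ and $X_n=w_n$. Let $\xi_n$ be the increments of $W$ on $[n,n+1]$, and let $f_n$ be the pathwise solution map. It is standard that the solution depends smoothly on the initial condition and on finite-dimensional Cameron–Martin shifts of the noise. By parabolic smoothing, $Df_n$ is compact.

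**Condition (H).** Put $\zeta_t=\sum_je_jW^j_{0,t}$, $v=w-\zeta$ and $R=1+\sup_{t\in[0,1]}|W_{0,t}|$. Incompressibility gives

$$\langle\mathcal Kw\cdot\nabla w,v\rangle=\langle\mathcal Kw\cdot\nabla\zeta,v\rangle.$$

Hence

$$\tfrac d{dt}\|v\|^2+2\nu\|\nabla v\|^2\le CR\|v\|^2+CR^3.$$

For every initial condition, therefore,

$$S:=\int_0^1\|\nabla w\|^2dt\le(1+\|w_0\|^2)e^{CR}.$$

A first variation $\rho$ solves $\partial_t\rho=\nu\Delta\rho-\mathcal Kw\cdot\nabla\rho-\mathcal K\rho\cdot\nabla w$. Since $\|\mathcal K\rho\|_\infty\le C\|\nabla\rho\|$, the energy estimate gives

$$\sup_{[0,1]}\|\rho\|^2+\nu\int_0^1\|\nabla\rho\|^2dt\le Ce^{CS}\|\rho_0\|^2.$$

A second variation solves the same equation with zero initial value and source $-\mathcal K\rho\cdot\nabla\tilde\rho-\mathcal K\tilde\rho\cdot\nabla\rho$. This source has $L^2(0,1;H^{-1})$-norm at most $Ce^{CS}\|\rho_0\|\|\tilde\rho_0\|$. Thus $\|Df_0\|+\|D^2f_0\|\le Ce^{CS}$.

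We may therefore take $\log\ell=C(1+\|X_0\|^2)e^{CR}$. This is integrable, because $\mathbb E\|X_0\|^2<\infty$ and $R$ is independent of $X_0$ and has Gaussian tails.

**Condition (T).** Let $\mathcal R:L^2((-1,0);\mathbb R^{\mathcal Z})\to E$ be the derivative of $w_0$ with respect to the noise on $[-1,0]$. Mattingly and Pardoux [MP, Propositions 3.4 and 3.5] prove the following under our assumptions on $\mathcal Z$. For each initial condition, almost surely, $\langle\mathcal R\mathcal R^*\phi,\phi\rangle>0$ for all $\phi\ne0$ simultaneously.

The state $w_{-1}$ is independent of the noise on $[-1,0]$. So $\mathcal R$ has dense range almost surely, and $\Pi^u\mathcal R$ maps onto $E^u$.

If $k\ge1$, choose deterministic orthonormal controls $\varphi_1,\dots,\varphi_k$ and define $Z$ and $W^\perp$ as in §6.4. Let $\Gamma(z)$ be the solution at time $0$, started from $w_{-1}$ and driven by $dW^\perp+\sum_iz_i\varphi_i\,dt$. Then $Z$ is independent of $(\Gamma,\xi^+)$, $\Gamma(Z)=X_0$, and $\partial_i\Gamma(Z)=\mathcal R\varphi_i$. So (T) holds, and Theorem 1 applies. ∎

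## 8. Many unstable directions: proof of Theorem 4

By Lévy's characterization, the martingale part of (1.3) is a standard Brownian motion. So every solution is an Ornstein–Uhlenbeck process. The stationary Ornstein–Uhlenbeck segment law is therefore the unique invariant measure of the time-one chain. It is ergodic and has all moments, and Theorem 2 applies.

**An upper bound.** The linearized equation has the explicit one-step solution

$$v_t=e^{-t}v_0+\int_0^te^{s-t}\sigma'(y_{s-1})v_{s-1}\,d\mathbf W_s,\qquad \sigma(x)=(\cos\kappa x,\sin\kappa x).$$

For $\kappa\ge2$, the rough integral estimate gives $\|A\|\le(\kappa+\|\mathbf W\|+\|y\|_{\mathcal D^\alpha_0})^C$. The constants in (6.1) are $O(\kappa)$, so $\mathbb E\|y\|_{\mathcal D_0^\alpha}\le C\kappa$. Hence, for a constant $C_*$ independent of $\kappa$,

$$\lambda_1\le\mathbb E\log^+\|A\|\le C_*\log\kappa. \tag{8.1}$$

**A lower bound.** We prove that for every $p\ge1$ and all sufficiently large $\kappa$,

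$$\lambda_1+\dots+\lambda_p\ge\tfrac p2\log\kappa-C_p. \tag{8.2}$$

Define a Brownian motion $B$ by $dB=-\sin(\kappa y_{t-1})\,dW^1+\cos(\kappa y_{t-1})\,dW^2$. For a smooth deterministic initial segment, with zero Gubinelli derivative, the linearized solution $v$ is adapted. Then $u(t)=e^tv_t$ solves the Itô equation

$$du(t)=c\,u(t-1)\,dB_t,\qquad c=e\kappa.$$

This is the singular equation studied in [Mo, Sch]. For $t\in[0,1]$ write $u_n(t)=u(n-1+t)$, so that

$$u_{n+1}(t)=u_n(1)+c\int_0^tu_n(s)\,dB_{n+s}.$$

Let $c$ be large and $1\le j\le p$. The map $z\mapsto\log c+2\pi\mathrm ij-\operatorname{Log}z$ is a contraction of the closed disc of radius $\frac12\log c$ around $\log c+2\pi\mathrm ij$. The fixed points $z_1,\dots,z_p$ are distinct, and satisfy

$$z_je^{z_j}=c,\qquad\operatorname{Re}z_j\ge\tfrac12\log c.$$

Take complex solutions with $u^i_0(t)=e^{z_it}$, and define

$$F_n(t_1,\dots,t_p)=\det\big(u_n^i(t_j)\big)_{i,j\le p}.$$

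Fix a point $(t_1,\dots,t_p)$ where $F_0\ne0$, and let $D_n$ be the value of $F_n$ there. Point evaluations have tempered norms on $E$. The volume statement of the multiplicative ergodic theorem therefore gives, almost surely,

$$\limsup_{n\to\infty}\tfrac1n\log|D_n|\le\lambda_1+\dots+\lambda_p+p. \tag{8.3}$$

*Step 1: the second moment.* Let $\mathbb Q$ be the Girsanov measure under which $B$ has drift one on $[0,n]$. Under $\mathbb Q$, given the past up to an integer time $l<n$, the variables $u^i_{l+1}(t)$ are jointly Gaussian. Their means are $Vu_l^i(t)$, where

$$Vu(t)=u(1)+c\int_0^tu(s)\,ds.$$

The bilinear covariance of $u^i_{l+1}(t)$ and $u^{i'}_{l+1}(t')$ is $c^2\int_0^{t\wedge t'}u_l^iu_l^{i'}\,ds$. This is symmetric in $i,i'$.

Expand the expected determinant by Wick's formula. Every term that contains a covariance cancels, by antisymmetry of the determinant. So the conditional mean of $F_{l+1}$ is $V^{\otimes p}F_l$. Since $Ve^{z_i\cdot}=e^{z_i}e^{z_i\cdot}$, we obtain

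$$\mathbb E_{\mathbb Q}D_n=D_0\,e^{n(z_1+\dots+z_p)}.$$

The Girsanov density has second moment $e^n$. By the Cauchy–Schwarz inequality,

$$\mathbb E|D_n|^2\ge|D_0|^2e^{-n}c^{pn}. \tag{8.4}$$

*Step 2: typical size.* The Carbery–Wright inequality [CW, Theorem 8] states that a nonzero polynomial $P$ of degree at most $2p$ in independent Gaussian variables satisfies

$$\mathbb P(|P|\le t\,\mathbb E|P|)\le Cp\,t^{1/(2p)}.$$

The constant does not depend on the number of variables. By approximation, the inequality holds in the sum of the Wiener chaoses of order at most $2p$.

Let $M_l=\mathbb E\big[|D_n|^2\mid B|_{[0,l]}\big]$. Each $u^i_n(t)$ is a sum of iterated Itô integrals with at most one integration in each unit interval. So, given $B|_{[0,l-1]}$, the nonnegative variable $M_l$ lies in the chaoses of order at most $2p$ in the next block of increments, and has mean $M_{l-1}$. It follows inductively that $M_l>0$ almost surely and that

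$$\mathbb E\big[(M_l/M_{l-1})^{-1/(4p)}\mid B|_{[0,l-1]}\big]\le C_p.$$

Iterating gives $\mathbb E(M_n/M_0)^{-1/(4p)}\le C_p^n$. By Markov's inequality there is a constant $C_p'$, independent of $\kappa$, such that

$$|D_n|^2\ge e^{-C_p'n}\,\mathbb E|D_n|^2$$

with probability tending to one. Together with (8.3) and (8.4), this proves (8.2).

**Conclusion.** Theorem 2, (8.1) and (8.2) give, for each $p$ and all large $\kappa$,

$$kC_*\log\kappa\ \ge\ \chi=h\ \ge\ \tfrac p2\log\kappa-C_p.$$

Since $p$ is arbitrary, $k\to\infty$ and $h/\log\kappa\to\infty$. ∎

## References

Result numbers in [GR1], [GRS] and [MP] refer to the arXiv versions.

[Bi] M. Biskamp, *Pesin's formula for random dynamical systems on $\mathbb R^d$*, arXiv:1201.1191.

[Bl] A. Blumenthal, *A volume-based approach to the multiplicative ergodic theorem on Banach spaces*, Discrete Contin. Dyn. Syst. 36 (2016).

[BY1] A. Blumenthal, L.-S. Young, *Entropy, volume growth and SRB measures for Banach space mappings*, Invent. Math. 207 (2017).

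[BY2] A. Blumenthal, L.-S. Young, *Equivalence of physical and SRB measures in random dynamical systems*, Nonlinearity 32 (2019).

[CW] A. Carbery, J. Wright, *Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$*, Math. Res. Lett. 8 (2001).

[FH] P. Friz, M. Hairer, *A Course on Rough Paths*, Springer, 2014.

[GIP] M. Gubinelli, P. Imkeller, N. Perkowski, *A Fourier analytic approach to pathwise stochastic integration*, Electron. J. Probab. 21 (2016).

[GR1] M. Ghani Varzaneh, S. Riedel, *A dynamical theory for singular stochastic delay differential equations II: Nonlinear equations and invariant manifolds*, Discrete Contin. Dyn. Syst. B 26 (2021).

[GR2] M. Ghani Varzaneh, S. Riedel, *Oseledets splitting and invariant manifolds on fields of Banach spaces*, arXiv:1912.07985.

[GRS] M. Ghani Varzaneh, S. Riedel, M. Scheutzow, *A dynamical theory for singular stochastic delay differential equations I*, arXiv:1903.01172.

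[GRST] M. Ghani Varzaneh, S. Riedel, A. Schmeding, N. Tapia, *The geometry of controlled rough paths*, arXiv, 2022.

[GTQ] C. González-Tokman, A. Quas, *A semi-invertible operator Oseledets theorem*, Ergodic Theory Dynam. Systems 34 (2014).

[HM1] M. Hairer, J. Mattingly, *Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing*, Ann. of Math. 164 (2006).

[HM2] M. Hairer, J. Mattingly, *Spectral gaps in Wasserstein distances and the 2D stochastic Navier–Stokes equations*, Ann. Probab. 36 (2008).

[Ka] A. Katok, *Lyapunov exponents, entropy and periodic orbits for diffeomorphisms*, Publ. Math. IHÉS 51 (1980).

[LLL] Z. Lian, R. Liu, K. Lu, *Unique ergodicity for the projective process of the 2D Navier–Stokes equation with nondegenerate noise*, arXiv:2608.18075.

[LS] Z. Li, L. Shu, *The metric entropy of random dynamical systems in a Banach space: Ruelle inequality*, Ergodic Theory Dynam. Systems 34 (2014).

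[LuZ] C. Luo, Y. Zhao, *Characterization of SRB measures for random dynamical systems in a Banach space*, arXiv:2210.08967.

[LWY] K. Lu, Q. Wang, L.-S. Young, *Strange attractors for periodically forced parabolic equations*, Mem. Amer. Math. Soc. 224 (2013).

[LY] F. Ledrappier, L.-S. Young, *Entropy formula for random transformations*, Probab. Theory Related Fields 80 (1988).

[LZ] Z. Lian, J. Zhang, *Uniqueness of SRB measures for stochastic differential equations*, arXiv:2611.01725.

[Ma] R. Mañé, *A proof of Pesin's formula*, Ergodic Theory Dynam. Systems 1 (1981).

[Mo] S.-E. A. Mohammed, *Nonlinear flows of stochastic linear delay equations*, Stochastics 17 (1986).

[MP] J. Mattingly, É. Pardoux, *Malliavin calculus for the stochastic 2D Navier–Stokes equation*, Comm. Pure Appl. Math. 59 (2006).

[PR] S. Punshon-Smith, T. Rosati, *Unique ergodicity of projective cocycles over the 2D stochastic Navier–Stokes equations*, arXiv:2609.01697.

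[PS] Ya. Pesin, Ya. Sinai, *Gibbs measures for partially hyperbolic attractors*, Ergodic Theory Dynam. Systems 2 (1982).

[Sch] M. Scheutzow, *Exponential growth rate for a singular linear stochastic delay differential equation*, arXiv:1201.2599.
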